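\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\pd}{\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Asymptotic Completeness in the Energy Space for Nonlinear
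Schr\"odinger Equations with Small Solitary Waves and a Threshold Resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns small $H^1$ solutions of a nonlinear Schr\"odinger equation
whose linear part has a single bound state. Gustafson, Nakanishi and Tsai
\cite{GNT} proved that every such solution splits, as $t\to\infty$, into a
solitary wave and a free wave, provided the linear flow obeys the endpoint
Strichartz estimate. For a rapidly decaying potential this proviso excludes
exactly one case, a resonance at zero energy. Our aim is to settle that case.
We show that the splitting persists for every defocusing power in the range of
\cite{GNT}, and that it fails for every focusing one.

We first recall what is known. For localized data, the asymptotic stability of
small solitary waves goes back to Soffer and Weinstein \cite{SW} and to Pillet
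and Wayne \cite{PW}. The energy space theory of \cite{GNT} was carried to
dimensions one and two by Mizumachi \cite{M1,M2}. Cuccagna and Maeda
\cite{CM1,CM2} extended it to any finite number of eigenvalues, under a Fermi
golden rule. All these works assume that the threshold is regular. At a
resonance, linear waves in $\R^3$ decay locally only like $t^{-1/2}$
\cite{JK,ES,Y}. This rate is not square integrable, so the endpoint estimate is
false. The results on the nonlinear flow with a threshold resonance that we
know of concern dimension one or point interactions; see for example
\cite{P,HKV}.

The equation we consider is
\begin{equation}\label{NLS}
 i\pd_t\psi=H\psi+g(\psi),\qquad H=-\Delta+V,\qquad
 \psi(0)=\psi_0\in H^1(\R^3).
\end{equation}
We write $(a,b)=\int\bar ab\,dx$, $\LR{a,b}=\Re(a,b)$ and
$\|\cdot\|_s=\|\cdot\|_{L^s(\R^3)}$.

\medskip
{\bf Assumption 1}: $V$ is real and $|V(x)|\le C\LR{x}^{-2\si}$ for some
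$\si>3/2$. The operator $H$ has exactly one eigenvalue $e_0$, and $e_0<0$.

\medskip
{\bf Assumption 2}: $g(\psi)=\lambda|\psi|^{p-1}\psi$, with $7/3\le p\le5$ and
$\lambda=1$ (defocusing) or $\lambda=-1$ (focusing).

\medskip
Let $\phi_0>0$ be the normalized eigenfunction, $P_d=\phi_0(\phi_0,\cdot)$ and
$P_c=1-P_d$. Zero is a \emph{resonance} if $H\phi_*=0$ for some nonzero
$\phi_*\in\dot H^1$. This is compatible with Assumption 1. For instance, take
$V=-2|x|^{-2}$ on $1<|x|<R$ and $V=0$ elsewhere. There are no eigenfunctions
with angular momentum $l\ge1$, because $l(l+1)\ge2$. As $R$ grows, radial bound
states emerge one at a time from resonances, and we stop at the second of these.

As in \cite{GNT}, small data give a unique solution in
$C(\R;H^1)\cap L^2_{loc}W^{1,6}$. It depends continuously on the data,
conserves mass and energy, and satisfies
$\sup_t\|\psi(t)\|_{H^1}\lec\|\psi_0\|_{H^1}$. There are nonlinear bound states
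$Q[z]\approx z\phi_0$, defined for small $z\in\C$, with $HQ+g(Q)=E[z]Q$. The
solution has a unique decomposition
\begin{equation}\label{dec}
 \psi(t)=Q[z(t)]+\eta(t),\qquad
 \LR{i\eta,\pd_{\Re z}Q[z]}=\LR{i\eta,\pd_{\Im z}Q[z]}=0 .
\end{equation}
We say that \emph{asymptotic completeness holds} if, for all sufficiently small
$\psi_0\in H^1$, there are $m_\infty\ge0$ and $\eta_+\in H^1\cap\Ran P_c$ with
\begin{equation}\label{AC}
 |z(t)|\to m_\infty,\qquad \|\eta(t)-e^{-itH}\eta_+\|_{H^1}\to0
 \qquad(t\to\infty).
\end{equation}
Our main result is the following.

\begin{theorem}[Criterion for completeness]\label{thm0}
Under Assumptions 1 and 2, asymptotic completeness holds if and only if zero is
not a resonance or $\lambda=1$.
\end{theorem}

Without a resonance this is the main theorem of \cite{GNT}, whose Strichartz
hypothesis then follows from \cite{GS,KT}. The resonant case consists of the
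next three theorems.

\begin{theorem}[Asymptotic stability and completeness]\label{thm1}
Let Assumptions 1 and 2 hold, let zero be a resonance, and let $\lambda=1$. If
$\|\psi_0\|_{H^1}$ is sufficiently small, then \eqref{AC} holds, and
\begin{equation}\label{mainest}
 \|\eta\|_{L^\infty_tH^1}^2
 +\int_0^\infty(|z|+\|\eta\|_6)^{p-1}\|\eta\|_6^2\,dt
 +\big\|\pd_t|z|^2\big\|_{L^1_t}\lec\|\eta(0)\|_{H^1}^2 .
\end{equation}
\end{theorem}

The integral in \eqref{mainest} replaces the endpoint Strichartz norm. We write
the dispersive wave as $q(t)\phi_*$ plus a remainder which does obey the
endpoint estimate. The coefficient $q$ solves a scalar equation of order $1/2$
in time, of the kind that governs a point nonlinearity on the line.
Harrop-Griffiths, Killip and Visan \cite{HKV} proved scattering for that model,
and we owe to them the idea of using the defocusing sign in the scalar
equation. Space-time estimates with the resonance subtracted are also the
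subject of \cite{X1}; we prove the ones we need.

\begin{theorem}[Solitary waves near the threshold]\label{thm2}
Let Assumptions 1 and 2 hold, let zero be a resonance, and let $\lambda=-1$ and
$p<3$. For every small $\ka>0$, \eqref{NLS} has a solution
$e^{i\ka^2t}u_\ka$ with $0<\|u_\ka\|_{H^1}\lec\ka^{(3-p)/(2p-2)}$. It does not
satisfy \eqref{AC}.
\end{theorem}

Bound states induced by resonances were studied in dimension one by Turner and
Weinstein \cite{TW}. For $p\ge3$, which includes the cubic equation, our
counterexample is not a solitary wave at all.

\begin{theorem}[Examples of trapped radiation]\label{thm3}
Let Assumptions 1 and 2 hold, let zero be a resonance, and let $\lambda=-1$ and
$p\ge3$. Put $\ga=10^{-3}$ and $\ka(t)=t^{-(p-1)/(2p-2+2\ga)}$. For every small
$\mu>0$ there is a solution of \eqref{NLS} with $\|\psi_0\|_{H^1}\lec\sqrt\mu$
of the form $\psi(t)=e^{-itH}\eta_++v(t)$, where $\eta_+\in H^1\cap\Ran P_c$
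and, as $t\to\infty$,
\[
 \|\nabla v(t)\|_2\to0,\qquad
 \inf_{\vartheta\in\R}\bigg\|v(t)-e^{i\vartheta}
 \sqrt{\frac{\mu\ka(t)}{2\pi}}\;\frac{e^{-\ka(t)|x|}}{|x|}\bigg\|_2\to0 .
\]
It does not satisfy \eqref{AC}.
\end{theorem}

Thus a fixed mass $\mu$ spreads to infinity, a little more slowly than
$\sqrt t$, and never becomes free. Such a component is called weakly localized.
General decomposition theorems leave room for it \cite{S,SS}, and a spreading
solution of an autonomous equation without potential was recently constructed
in \cite{X2}. In Theorem \ref{thm3} it occurs for a pure power and arbitrarily
small data. The proof uses a sparse train of incoming wave packets, as do the
slowly decaying examples of \cite{GNT}. We solve backward in time and choose
the packets by Brouwer's theorem, in the manner of the multi-soliton
construction of \cite{CMM}.

\medskip\noindent{\bf Remarks:}
Theorem \ref{thm1} allows higher order terms of either sign in $g$; see the end
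of Section \ref{sec:stab}. We do not treat the Hartree nonlinearities which are
also covered by \cite{GNT}. An eigenvalue at zero is excluded by Assumption 1,
as it is there.

\section{Preliminaries}

From now on zero is a resonance. This section collects the facts about the
nonlinear ground states, and proves the linear estimates that replace the
Strichartz hypothesis.

The first lemma is taken from \cite[Sections 2 and 3.2]{GNT}. Its proof there
uses no dispersive estimate.

\begin{lemma}[Nonlinear ground states]\label{lem:Q}
As $z\to0$ we have $E[z]\to e_0$, and $Q[z]=z\phi_0+o(|z|^2)$,
$DQ[z]=(1,i)\phi_0+o(|z|)$ in $H^2\cap W^{1,1}$, where $D$ is the real
derivative in $z$. In \eqref{dec}, $|z|+\|\eta\|_{H^1}\lec\|\psi\|_{H^1}$ and
$P_d\eta=L[z]P_c\eta$. Here $L[z]:L^2+L^\infty\to\C\phi_0$ is real-linear,
continuous in $z$, and of norm $O(|z|)$. For a small solution,
\begin{gather*}
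 i\pd_t\eta=H\eta+g(Q+\eta)-g(Q)-iDQ[z](\dot z+iEz),\\
 |\dot z+iEz|\lec\|g(Q+\eta)-g(Q)-Dg(Q)\eta\|_{L^1+L^\infty}.
\end{gather*}
\end{lemma}

Let $L^{2,s}=\LR{x}^{-s}L^2$, $R(\tau)=(H-\tau)^{-1}$ and
$R_0(\tau)=(-\Delta-\tau)^{-1}$. For real $\tau$ we take the limit from above,
and $\Im\sqrt\tau\ge0$. Put $A=(H+C_0)^{1/2}$ with $C_0=\|V\|_\infty+1$. We use
the following standard facts.
\begin{itemize}
\item $\|Au\|_s\sim\|u\|_{W^{1,s}}$ for $1<s<\infty$
\cite[Section 1]{GNT}.
\item For each $\tau_0>0$, $R(\tau)P_c:L^{2,\si}\to L^{2,-\si}$ is uniformly
bounded on $\{\Im\tau\ge0,\ |\tau|\ge\tau_0\}$. For $\tau>0$, $1+R_0(\tau)V$ is
invertible on $L^{2,-\si}$ \cite{Ag}.
\item The free Strichartz estimates hold, including the endpoint \cite{KT}.
\item Multiplication by the indicator function of an interval is bounded on
$\dot H^{\pm1/4}(\R)$, uniformly in the interval. Also
$\dot H^{1/4}(\R)\subset L^4$.
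\end{itemize}

A solution of $H\phi=0$ in $\dot H^1$ is a solution of $\phi=-R_0(0)V\phi$ in
$L^{2,-\si}$, and conversely. It satisfies
$\phi=-(4\pi|x|)^{-1}\int V\phi+O(|x|^{-2})$; compare \cite{JK}. Since zero is
not an eigenvalue, these solutions form a line. It is spanned by a real function
$\phi_*$ with
\[
 \int V\phi_*=-\sqrt{4\pi},\qquad |\phi_*|\lec\LR{x}^{-1},\qquad
 |\nabla\phi_*|\lec\LR{x}^{-2},\qquad(\phi_0,\phi_*)=0 .
\]
Fix a real $w\in C_c^\infty$ with $(w,\phi_0)=0$ and $(w,\phi_*)=1$, and split
any function as
\[
 u=q[u]\phi_*+\xi[u],\qquad q[u]:=(w,u).
\]
Fractional powers of $H$ are taken on $\Ran P_c$.

\begin{lemma}[Sobolev inequalities]\label{lem:sob}
Let $u\in H^1\cap\Ran P_c$, $0<\ell\le1$ and $3<s\le6$. Then
$\|\nabla\xi[u]\|_2\lec\|H^{1/2}u\|_2$, and
\begin{equation}\label{GN}
 |q[u]|+\|u\|_s+\|\nabla u\|_2\lec_s
 \ell^{1/2}\|u\|_2+\ell^{-1/2}\|H^{1/2}u\|_2 .
\end{equation}
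\end{lemma}

\begin{proof}
The quadratic form of $H$ is a compact perturbation of the square of the
$\dot H^1$ norm. It is nonnegative on $\{\phi_0\}^\perp$ and vanishes there only
on $\C\phi_*$. Hence it is coercive on $\{\phi_0,w\}^\perp$. Its values at $u$
and at $\xi=\xi[u]$ agree, which gives the first claim.

Let $n$ be the right side of \eqref{GN}, and $\Omega=\{|x|<C/\ell\}$ with $C$
large. Then $\|\phi_*\|_{L^2(\Omega)}\sim\ell^{-1/2}$, so
$\ell^{-1/2}|q|\lec\|u\|_2+\ell^{-1}\|\xi\|_6$. This bounds $q$, and hence
$\nabla u$. The function $u_1=u-q\phi_*1_\Omega$ has
$\|u_1\|_2\lec\ell^{-1/2}n$ and $\|u_1\|_6\lec\ell^{1/2}n$. Thus
$\|u_1\|_s\lec n$. Finally $\phi_*\in L^s$.
\end{proof}

\begin{lemma}[Low energy resolvent]\label{lem:res}
There is a function $d(\tau)=-i\sqrt\tau\,(1+o(1))$, as $\tau\to0$, with the
following property. If $\tau\ne0$ is small, $\Im\tau\ge0$ and $u=R(\tau)P_cG$,
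then
\[
 \|\xi[u]\|_{L^{2,-\si}}+|\tau|^{-1/2}\big|d(\tau)q[u]-(\phi_*,G)\big|
 \lec\|G\|_{L^{2,\si}} .
\]
\end{lemma}

\begin{proof}
We may assume $G=P_cG$. Put $S=R_0(\tau)-R_0(0)$. By dominated convergence in
the kernel, $S=\frac{i\sqrt\tau}{4\pi}(1,\cdot)+o(|\tau|^{1/2})$ in the
Hilbert--Schmidt norm from $L^{2,\si}$ to $L^{2,-\si}$. The resolvent identity
reads
\[
 (1+R_0(0)V)\xi=R_0(\tau)G-SVu .
\]
The Fredholm operator on the left is injective on $\{w\}^\perp$. Therefore
$\|\xi\|_{L^{2,-\si}}\lec\|G\|_{L^{2,\si}}+|\tau|^{1/2}|q|$. Pairing with
$V\phi_*$ annihilates the left side. With $d(\tau):=-(V\phi_*,SV\phi_*)$, we get
\[
 d(\tau)q=(\phi_*,G)+O\big(|\tau|^{1/2}\|G\|_{L^{2,\si}}+|\tau||q|\big).
\]
Hence $|\tau|^{1/2}|q|\lec\|G\|_{L^{2,\si}}$, and both claims follow.
\end{proof}

Let $\hat u(\tau)=\int e^{i\tau t}u(t)\,dt$. The spaces $\dot H^{\pm1/4}$ always
refer to the time variable. Let $\Gamma F=-i\int_{-\infty}^te^{i(t-s)\Delta}F\,ds$.

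\begin{lemma}[Free waves with a localized source]\label{lem:free}
For a scalar function $b(t)$, put $\cT b=\Gamma(bV\phi_*)-b\phi_*$. Then
$\|\cT b\|_{L^2_tL^6}\lec\|b\|_{\dot H^{1/4}}$. Moreover
\begin{equation}\label{freedual}
 \|(V\phi_*,\Gamma F)-(\phi_*,F)\|_{\dot H^{-1/4}}\lec\|F\|_{L^2_tL^{6/5}},
 \qquad
 \|(V\phi_*,e^{it\Delta}u_0)\|_{\dot H^{-1/4}}\lec\|u_0\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $P_M$ be the Littlewood--Paley projections in $x$, $M\in2^{\mathbb Z}$.
Since $\Delta\phi_*=V\phi_*\in L^1$, Bernstein's inequality gives
\[
 \|P_M(V\phi_*)\|_{6/5}+\|P_M\phi_*\|_6\lec M^{1/2},\qquad
 \|P_M\phi_*\|_{6/5}\lec M^{-3/2}.
\]
We also have $\cT b=\Gamma(-i\dot b\phi_*)$. By the endpoint Strichartz
estimate, $\|P_M\cT b\|_{L^2_tL^6}$ is therefore bounded both by
$M^{1/2}\|b\|_{L^2}$ and by $M^{-3/2}\|\dot b\|_{L^2}$. Splitting $\hat b$ at
$|\tau|=M^2$, we obtain
\[
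 \|\cT b\|_{L^2_tL^6}^2\lec\sum_M\|P_M\cT b\|_{L^2_tL^6}^2
 \lec\int\sum_M\min(M,\tau^2M^{-3})|\hat b|^2d\tau
 \lec\|b\|_{\dot H^{1/4}}^2 .
\]
The first bound in \eqref{freedual} is dual to the time reversal of this one.
The second follows from Plancherel's theorem in polar coordinates, because the
spatial Fourier transform of $V\phi_*$ is bounded.
\end{proof}

\begin{proposition}[Strichartz estimates with a resonance]\label{prop:lin}
Let $F\in L^2_tL^{6/5}$ be supported in a bounded interval of $[0,\infty)$. Let
$u$ solve $i\pd_tu=Hu+P_cF$ for $t>0$, with $u(0)=u_0\in\Ran P_c$, and set $u=0$
for $t<0$. Put $q=q[u]$, $\xi=\xi[u]$, $f=(\phi_*,F)$ and
$N_j=\|u_0\|_{H^j}+\|F\|_{L^2_tW^{j,6/5}}$. Then $q\in\dot H^{1/4}$. For each
small $\tau_0>0$ and $j=0,1$,
\begin{gather}
 \|\xi\|_{L^2_tL^{2,-\si}}+\big\||\tau|^{1/4}\hat q\big\|_{L^2(|\tau|>\tau_0)}
 +\big\||\tau|^{-1/4}(d\hat q+\hat f)\big\|_{L^2(|\tau|<\tau_0)}
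 \lec_{\tau_0}N_0,\label{lin1}\\
 \|\xi\|_{L^2_tW^{j,6}}\lec N_j+\|q\|_{\dot H^{1/4}},\label{lin2}\\
 \Big\|\int e^{isH}P_cF(s)\,ds\Big\|_{H^j}
 \lec\|F\|_{L^2_tW^{j,6/5}}+\|f\|_{\dot H^{-1/4}}.\label{lin3}
\end{gather}
\end{proposition}

\begin{proof}
We may assume $F=P_cF$. Let $U=1_{t>0}e^{it\Delta}u_0+\Gamma F$. Then
$\|U\|_{L^2_tL^{2,-\si}}\lec\|U\|_{L^2_tL^6}\lec N_0$. The difference $u-U$ has
zero data and solves the equation with source $VU$. Hence
\[
 \hat u=P_c\hat U-R(\tau)P_cV\hat U .
\]
Here and below one first takes $\Im\tau>0$, where the bounds are uniform, and
then lets $\Im\tau\to0$. Lemma \ref{lem:res}, the resolvent bound for
$|\tau|\ge\tau_0$ and Plancherel's theorem give the first term of \eqref{lin1}.
They also give
\[
 d\hat q=-(V\phi_*,\hat U)+O\big(|\tau|^{1/2}\|\hat U\|_{L^{2,-\si}}\big),
 \qquad|\tau|<\tau_0 .
\]
By \eqref{freedual}, this proves the third term. For $t>0$ we have
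$i\dot q=(Hw,\xi)+(w,F)$, which is $O(N_0)$ in $L^2_t$, and the jump of $q$ at
$t=0$ is $O(N_0)$. This proves the second term. Since $f\in L^1\cap L^2$, it
follows that $q\in\dot H^{1/4}$.

Duhamel's formula gives $\xi=U+\Gamma(V\xi)+\cT q$. As
$\|V\xi\|_{6/5}\lec\|\xi\|_{L^{2,-\si}}$, we get \eqref{lin2} for $j=0$. For
$j=1$, apply what has been proved to $Au$. Since $A\phi_*=C_0^{1/2}\phi_*$,
\eqref{lin1} yields $\|q[Au]-C_0^{1/2}q\|_{\dot H^{1/4}}\lec N_1$. So
$\|\xi[Au]\|_{L^2_tL^6}\lec N_1+\|q\|_{\dot H^{1/4}}$, and it remains to note
that $\xi[u]=\xi[A^{-1}\xi[Au]]$.

Taking $F=0$ and using both time directions, we find
\begin{equation}\label{hom}
 \|q[e^{-itH}u_0]\|_{\dot H^{1/4}}+\|\xi[e^{-itH}u_0]\|_{L^2_tL^6}\lec\|u_0\|_2 .
\end{equation}
Its dual is \eqref{lin3} with $j=0$. For $j=1$, replace $F$ by $AF$.
\end{proof}

The loss caused by the resonance disappears after multiplication by a power of
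$H$. Put
\[
 K=H^{1/4}A^{1/2}P_c,\qquad B=HA^{-2}P_c .
\]

\begin{corollary}\label{cor:K}
We have
\begin{equation}\label{homK}
 \|A^{-1}Ke^{-itH}h\|_{L^2_tL^6}\lec\|h\|_2 .
\end{equation}
For $u$ as in Proposition \ref{prop:lin},
\begin{equation}\label{KB}
 \|Ku\|_{L^\infty_tL^2}+\|Bu\|_{L^2_tW^{1,6}}
 \lec\|Ku_0\|_2+\|F\|_{L^2_tW^{1,6/5}} .
\end{equation}
For $u\in H^1\cap\Ran P_c$, $3<s\le6$ and $0<\ell<1/2$,
\begin{equation}\label{logsob}
 |q[u]|+\|u\|_s+\|\nabla u\|_2\lec_s|\log\ell|\,\|Ku\|_2+\ell^{1/2}\|u\|_2 .
\end{equation}
\end{corollary}

\begin{proof}
For a solution of the homogeneous equation, applying $H^{1/4}$ multiplies
$\hat q$ by $\tau^{1/4}$. So \eqref{hom} bounds the $q$ component in
\eqref{homK} in $L^2_t$, and the $\xi$ component in $L^2_tL^6$. The dual of
\eqref{homK}, applied to $AF$, bounds $Ku$.

Since $AB=(A^{-1}K)(H^{1/2}A^{-1})K$, \eqref{homK} also bounds the contribution
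of $u_0$ to $Bu$. So let $u_0=0$. The function $\tilde u=HA^{-1}u$ has the source
$HA^{-1}P_cF$, which is orthogonal to $\phi_*$. Hence \eqref{lin1} and
\eqref{lin2} bound $\xi[\tilde u]$ in $L^2_tL^6$. Moreover
$q[\tilde u]=(Hw,\xi[A^{-1}u])$ is bounded in $L^2_t$ by \eqref{lin1}. This
proves \eqref{KB}.

For \eqref{logsob}, cut $u$ into its spectral pieces with $H<\ell^2$, with
$H\ge1$, and $O(|\log\ell|)$ dyadic pieces in between. Apply \eqref{GN} to each
piece at its own frequency.
\end{proof}

\section{Asymptotic stability and completeness}\label{sec:stab}

Here we prove Theorem \ref{thm1}. Thus $\lambda=1$, and $\de=\|\psi_0\|_{H^1}$
is small. By Lemma \ref{lem:Q}, $u=P_c\eta$ solves $i\pd_tu=Hu+P_cF$, where
\[
 F=F_0+F_1,\qquad F_0=g(Q+\eta)-g(Q),\qquad F_1=-iP_cDQ[z](\dot z+iEz).
\]
We write $q=q[u]$ and $\xi=\xi[u]$.

\subsection{Estimates on the nonlinearity}

At a fixed time, put
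\[
 n=|z|+\|\eta\|_6\lec\de,\qquad \Theta=n^{p-1}\|\eta\|_6^2,\qquad
 b=(|Q|+|\eta|)^{p-1},\qquad\cD=\int b|\eta|^2dx .
\]

\begin{lemma}
We have
\begin{gather}
 |(\eta,F_0)|\lec\cD\lec\Re(\eta,F_0),\label{n1}\\
 \Theta\lec\cD+\de\|\xi\|_6^2,\label{n2}\\
 \big|\pd_t|z|^2\big|\lec\Theta,\qquad|(u,F)-(\eta,F_0)|\lec\de\Theta,\label{n3}\\
 \|F\|_{W^{1,6/5}}^2\lec\de\big(\cD+\|\xi\|_{W^{1,6}}^2\big).\label{n4}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{n1} hold for the integrands, by the monotonicity of $g$. This
is the only use of the sign of $\lambda$.

We have $q=(w,\eta)$, and $|Q|\gec|z|$ on the support of $w$. So
$(|z|+|q|)^{p-1}|q|^2\lec\cD$. Also $\|\eta\|_6\lec|q|+\|\xi\|_6$. Considering
the cases $\|\xi\|_6\le|q|$ and $\|\xi\|_6>|q|$, we get \eqref{n2}.

Lemma \ref{lem:Q} and H\"older's inequality give
$|\dot z+iEz|\lec n^{p-2}\|\eta\|_6^2$. Hence
\[
 \big|\pd_t|z|^2\big|+\|F_1\|_{W^{1,6/5}}\lec|z|\,|\dot z+iEz|\lec\Theta .
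\]
Since $|F_0|\lec b|\eta|$, we also have
$|(P_d\eta,F_0)|\lec|z|\,n^{p-1}\|\eta\|_6^2$. This proves \eqref{n3}.

As $2\le3(p-1)/2\le6$, we have $\|b\|_{3/2}\lec\de^{p-1}$. Thus
$\|F_0\|_{6/5}^2\lec\|b\|_{3/2}\cD\lec\de\cD$. Next,
\[
 |\nabla F_0|\lec b|\nabla\xi|+b\big(|q\nabla\phi_*|+|\nabla P_d\eta|\big)
 +(|Q|+|\eta|)^{p-2}|\eta||\nabla Q| .
\]
The first term has $L^{6/5}$ norm $O(\de\|\nabla\xi\|_6)$. The functions
$\nabla\phi_*$, $\nabla\phi_0$ and $\nabla Q/|z|$ are bounded in $L^{6/(6-p)}$,
because $3/2<6/(6-p)\le6$. So the other terms have $L^{6/5}$ norm
$O(n^{p-1}\|\eta\|_6)=O((\de\Theta)^{1/2})$. With \eqref{n2} this gives
\eqref{n4}.
\end{proof}

\subsection{Asymptotic stability and completeness}

Fix $T<\infty$. Replace $F$ by $1_{[0,T]}F$, and continue $u$ beyond $T$ by the
linear flow. Proposition \ref{prop:lin} applies; put $N=N_1$ and
\[
 \cX=\int_0^T\cD\,dt+\|\xi\|_{L^2_tW^{1,6}}^2+\|q\|_{\dot H^{1/4}}^2<\infty .
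\]
By \eqref{n2} and \eqref{n4},
\begin{equation}\label{NX}
 \int_0^T\Theta\,dt\lec\cX,\qquad N^2\lec\|\eta(0)\|_{H^1}^2+\de\cX .
\end{equation}
We pair the source with the solution. Since $(u,F)=\bar qf+(\xi,F)$ and
$\|f\|_{L^2}\lec N$, Plancherel's theorem, \eqref{lin1} and \eqref{n3} give
\begin{equation}\label{action}
 \bigg|\int_0^T(\eta,F_0)\,dt
 +\frac1{2\pi}\int_{|\tau|<\tau_0}d(\tau)|\hat q|^2d\tau\bigg|
 \lec_{\tau_0}N\cX^{1/2}+\de\cX .
\end{equation}
The two terms on the left lie in a common half plane. Indeed, by \eqref{n1} we
can fix a small $\vartheta>0$ such that $\Re\,e^{i\vartheta}(\eta,F_0)\gec\cD$.
To leading order, $d(\tau)$ equals $|\tau|^{1/2}$ for $\tau<0$ and
$-i|\tau|^{1/2}$ for $\tau>0$. So we can then fix $\tau_0$ such that
$\Re\,e^{i\vartheta}d(\tau)\gec|\tau|^{1/2}$ for $|\tau|<\tau_0$. Using
\eqref{lin1} for $|\tau|>\tau_0$, and \eqref{lin2} for $\xi$, we deduce from
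\eqref{action} that
\[
 \cX\lec N^2+N\cX^{1/2}+\de\cX .
\]
With \eqref{NX} and $\de$ small, this yields
$\cX+N^2\lec\|\eta(0)\|_{H^1}^2$, uniformly in $T$. By \eqref{lin1} again,
\[
 \|1_{[0,T]}(\phi_*,F)\|_{\dot H^{-1/4}}\lec\|q\|_{\dot H^{1/4}}+N
 \lec\|\eta(0)\|_{H^1}.
\]
Now \eqref{lin3} bounds $\|\eta(T)\|_{H^1}$. Together with \eqref{n3}, this
proves \eqref{mainest} and the convergence of $|z(t)|$.

Letting $T\to\infty$, we find $F\in L^2((0,\infty);W^{1,6/5})$ and
$f:=1_{t>0}(\phi_*,F)\in\dot H^{-1/4}$. The sharp cutoffs are uniformly bounded
on $\dot H^{-1/4}$, and $C_c^\infty$ is dense in this space. Hence
$1_{[S,T]}f\to0$ in $\dot H^{-1/4}$ as $S,T\to\infty$. By \eqref{lin3},
$e^{itH}u(t)$ converges in $H^1$ to some $\eta_+\in\Ran P_c$. In particular
$u(t)\to0$ weakly in $H^1$, so $P_d\eta=L[z]u\to0$. This proves Theorem
\ref{thm1}.\qed

\medskip
For $p<5$, one may add to $g$ a gauge covariant $C^2$ term $g_1$, real on $\R$,
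with $g_1(0)=g_1'(0)=0$ and $|g_1''(s)|\lec s^{p_1-2}+s^3$ for $s>0$, where
$p<p_1\le5$. Its contributions to the upper bounds above are dominated by those
of the powers $p$ and $5$. For any $\nu>0$, its contribution to $(\eta,F_0)$ is
at most $\nu\cD+C_\nu\de^{5-p}\Theta$, which is absorbed in \eqref{action}.

\section{Examples of solitary waves near the threshold}

In this section and the next, $\lambda=-1$. Both counterexamples are built from
the weakly bound state which a small attractive perturbation draws out of the
resonance. For small $\ka>0$, define
\[
 a(\ka)=\frac1{(w,R(-\ka^2)w)},\qquad
 \chi_\ka=\frac{R(-\ka^2)w}{\|R(-\ka^2)w\|_2},\qquad q_\ka=(w,\chi_\ka).
\]
Then $\chi_\ka\in\Ran P_c$ is real, and $(H+\ka^2)\chi_\ka=a(\ka)q_\ka w$. So
$-\ka^2$ is an eigenvalue of
\[
 H_\ka:=H-a(\ka)\,w(w,\cdot).
\]
It is the only negative one on $\Ran P_c$, because the perturbation has rank
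one. We also put $|h|_\ka=\|h\|_{6/5}+\ka^{-1/2}|(\phi_*,h)|$.

\begin{lemma}[Weakly bound states]\label{lem:chi}
As $\ka\to0$, we have $a(\ka)=\ka(1+o(1))$, $q_\ka=\sqrt{2\ka}\,(1+o(1))$, and
$\chi_\ka-(\ka/2\pi)^{1/2}e^{-\ka|x|}/|x|\to0$ in $L^2$. Moreover,
\begin{gather*}
 \|H^{1/2}\chi_\ka\|_2+\|\xi[\chi_\ka]\|_6\lec\ka,\qquad
 |a'(\ka)|+\ka^{1/2}|\pd_\ka q_\ka|\lec1,\qquad
 |\chi_\ka|_\ka+\ka|\pd_\ka\chi_\ka|_\ka\lec\ka^{-1},\\
 \|\chi_\ka\|_s\lec\ka^{3/2-3/s}\quad(1\le s<3),\qquad
 \|\chi_\ka\|_{W^{1,s}}\lec\ka^{1/2}\quad(3<s\le6).
\end{gather*}
\end{lemma}

\begin{proof}
Lemma \ref{lem:res} gives the asymptotics of $a$, and
$\chi_\ka/q_\ka=\phi_*+O(\ka)$ in $L^{2,-\si}$. Thus
\[
 \chi_\ka=q_\ka R_0(-\ka^2)h_\ka,\qquad
 h_\ka=aw-V\chi_\ka/q_\ka\to-V\phi_*\ \text{ in }L^1 .
\]
By Plancherel's theorem,
$R_0(-\ka^2)h_\ka=e^{-\ka|x|}/(\sqrt{4\pi}|x|)+o(\ka^{-1/2})$ in $L^2$. This
gives the asymptotics of $q_\ka$ and $\chi_\ka$. Next,
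$\|H^{1/2}\chi_\ka\|_2^2\le aq_\ka^2\lec\ka^2$, and Lemma \ref{lem:sob} bounds
$\xi[\chi_\ka]$. So $h_\ka$ is bounded in $L^1\cap L^6$, and Young's inequality
gives the last line. Also
$(\phi_*,\chi_\ka)=aq_\ka/\ka^2=O(\ka^{-1/2})$, which bounds $|\chi_\ka|_\ka$.

Differentiation gives $a'=2\ka/q_\ka^2$ and
$\ka\pd_\ka\chi_\ka=-2(h-(\chi_\ka,h)\chi_\ka)$, where
$h=\ka^2R(-\ka^2)\chi_\ka$. We have $\|h\|_2\le1$ and $\|H^{1/2}h\|_2\le\ka$, so
$|q[h]|+\|h\|_6\lec\ka^{1/2}$ by \eqref{GN}. Finally,
$h=R_0(-\ka^2)(\ka^2\chi_\ka-Vh)$ gives $\|h\|_{6/5}\lec\ka^{-1}$, and
$(\phi_*,h)=(\phi_*,\chi_\ka)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
All functions in this proof are real. Put $\tilde\chi=\chi_\ka/q_\ka$. By Lemma
\ref{lem:chi} and interpolation, $\|\tilde\chi\|_{6p/5}^p\lec\ka^{-1/5}$, and
$\tilde\chi\to\phi_*$ in $L^{p+1}$.

Let $\mathcal N=\{v\in H^1:(w,v)=0\}$ and
$\|v\|_{(\ka)}=\|\nabla v\|_2+\ka\|v\|_2$. The form of $H+\ka^2$ is negative on
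$\R\phi_0\subset\mathcal N$, uniformly in $\ka$. By Lemma \ref{lem:sob}, it
dominates $\|v\|_{(\ka)}^2$ on $\mathcal N\cap\Ran P_c$. So for each
$G\in L^{6/5}$ there is a unique $v=S_\ka G\in\mathcal N$ with
$(H+\ka^2)v-G\in\R w$, and $\|v\|_{(\ka)}\lec\|G\|_{6/5}$.

Let $\alpha=c\ka^{1/(p-1)}$, with $c$ in a compact subset of $(0,\infty)$. We
solve
\[
 v=S_\ka(|u|^{p-1}u),\qquad u=\alpha\tilde\chi+v,
\]
in the ball $\|v\|_{(\ka)}\le\alpha\ka^{3/4}$. In this ball,
\[
 \|v\|_{6p/5}^p\le\|v\|_2^{(5-p)/2}\|v\|_6^{(3p-5)/2}
 \lec\alpha^p\ka^{5(p-2)/4}=o(\alpha^p),\qquad
 \|u\|_{H^1}\lec\alpha\ka^{-1/2}=o(1),
\]
since $2<p<3$. Thus $\||u|^p\|_{6/5}\lec\alpha^p\ka^{-1/5}\lec\alpha\ka^{4/5}$,
and the ball is mapped into itself. The Lipschitz constant is
$O(\|u\|_{H^1}^{p-1})$. Hence there is a fixed point, continuous in $c$.

It satisfies $(H+\ka^2)u-|u|^{p-1}u=\nu w$ for some $\nu\in\R$. Pairing with
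$\tilde\chi$, we find
\begin{align*}
 \nu&=a\alpha-\alpha^p\|\tilde\chi\|_{p+1}^{p+1}
 +O\big(\alpha^{p-1}\|\tilde\chi\|_{6p/5}^p\|v\|_6
 +\|\tilde\chi\|_6\|v\|_{6p/5}^p\big)\\
 &=\alpha\ka\big(1-c^{p-1}\|\phi_*\|_{p+1}^{p+1}+o(1)\big).
\end{align*}
So $\nu=0$ for some $c$. The corresponding $u=u_\ka$ is nonzero, because
$(w,u)=\alpha$.

The solution $e^{i\ka^2t}u_\ka$ has a compact orbit in $H^1$. If \eqref{AC} held,
this would force $\eta_+=0$, and then $u_\ka=Q[z]$ for some small $z$. This is
impossible, since $E[z]$ is close to $e_0$ and not to $-\ka^2$.
\end{proof}

\section{Examples of trapped radiation}

We now prove Theorem \ref{thm3}, so $3\le p\le5$. The idea is as follows. A
solitary wave of amplitude $m$ acts on slow waves as the rank one perturbation
in $H_\ka$, with $\ka\sim m^{p-1}$. We put the mass $\mu$ into the state
$\chi_\ka$. We then use incoming wave packets to drive $m$ to zero, so slowly
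that this mass follows $\chi_\ka$.

\subsection{Two linear lemmas}

For a bounded interval $I$ and small $\ka$, define
\begin{align*}
 \|u\|_X&=\big\|(\ka^2+|\tau|)^{1/4}\,\widehat{1_Iq[u]}\big\|_{L^2}
 +\|\xi[u]\|_{L^2(I;L^6)},\\
 \|F\|_Y&=\|(\phi_*,F)\|_S+\|F\|_{L^2(I;L^{6/5})},\qquad
 \|f\|_S=\big\|(\ka^2+|\tau|)^{-1/4}\,\widehat{1_If}\big\|_{L^2}.
\end{align*}
The following bounds are immediate; all time norms are taken on $I$:
\begin{equation}\label{XY}
\begin{gathered}
 \Big|\int_I(u,F)\,dt\Big|\lec\|u\|_X\|F\|_Y,\qquad
 \ka^{1/2}\|q[u]\|_{L^2}+\|q[u]\|_{L^4}\lec\|u\|_X,\\
 \|f\|_S\lec\min\big(\ka^{-1/2}\|f\|_{L^2},\|f\|_{L^{4/3}}\big),\qquad
 \|F\|_Y\lec\big\||F|_\ka\big\|_{L^2},\\
 \|(h,u)\|_{L^2}\lec\sup_I|h(t)|_\ka\,\|u\|_X .
\end{gathered}
\end{equation}

\begin{lemma}[Local decay for $H_\ka$]\label{lem:Hk}
Let $u\in C(I;H^1\cap\Ran P_c)$ solve $i\pd_tu=H_\ka u+P_cF$ on $I$. Then,
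uniformly in $I$ and in small $\ka$,
\[
 \|u\|_X\lec n_0:=\sup_I\|u\|_2+\ka\|(\chi_\ka,u)\|_{L^2(I)}+\|F\|_Y .
\]
\end{lemma}

\begin{proof}
Extend $u$ and $F$ by zero, and let $q=q[u]$ and $f=(\phi_*,F)$. Then $u$ is the
difference of two solutions as in Proposition \ref{prop:lin}. One starts at the
left end of $I$, with source $F-aqw$. The other starts at the right end, with no
source. So \eqref{lin1} and \eqref{lin2} (with $j=0$) hold for $u$, with $f$
replaced by $f-aq$ and with $N_0\lec n_0+\ka^{1/2}\|u\|_X$. In particular
$\|u\|_X<\infty$.

Fix $\tau_0$ so small that $|d(\tau)+i\sqrt\tau|\le|\tau|^{1/2}/10$ for
$|\tau|<\tau_0$. For such $\tau$ outside $\Omega=[-4\ka^2,-\ka^2/4]$, we have
$|d(\tau)-a|\gec\ka+|\tau|^{1/2}$. Hence \eqref{lin1} gives
\[
 \big\|(\ka^2+|\tau|)^{1/4}\hat q\big\|_{L^2(\R\setminus\Omega)}
 \lec n_0+\ka^{1/2}\|u\|_X .
\]

To treat $\Omega$, let $\Pi$ be the multiplier $\varpi(\tau/\ka^2)$, where
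$\varpi\in C_c^\infty((-8,-1/8))$ is real and equal to $1$ on $[-4,-1/4]$. Put
$v=\Pi u$ and $\mathcal E^2=\int(\|H^{1/2}v\|_2^2+\ka^2\|v\|_2^2)\,dt$. Using
\eqref{GN} with $\ell$ a large multiple of $\ka$, we get
$\|H^{1/2}v\|_2^2\le2\LR{H_\ka v,v}+C\ka^2\|v\|_2^2$. In addition,
$\LR{H_\ka v,v}+\ka^2|(\chi_\ka,v)|^2\ge0$, and $-\tau\ge\ka^2/8$ on the support
of $\hat v$. Therefore
\[
 \mathcal E^2\lec\int\LR{(H_\ka-i\pd_t)v,v}\,dt+n_0^2 .
\]
By the equation, the integral is bounded by
$|\int(F,\Pi v)\,dt|+n_0\|\Pi v\|_{L^\infty_tL^2}$. The second term accounts for
the jumps of $u$ at the ends of $I$. Lemma \ref{lem:sob} and Bernstein's
inequality in $t$ give
\[
 \ka^{1/2}\|q[v]\|_{L^2}+\|\xi[v]\|_{L^2_tL^6}+\|v\|_{L^\infty_tL^2}
 \lec\mathcal E,
\]
and the same holds for $\Pi v$. Thus $\mathcal E^2\lec n_0\mathcal E+n_0^2$, and
so $\ka^{1/2}\|\hat q\|_{L^2(\Omega)}\lec n_0$. With \eqref{lin2} we obtain
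$\|u\|_X\lec n_0+\ka^{1/2}\|u\|_X$, which proves the lemma.
\end{proof}

The second lemma provides the wave packets. It is proved in the Appendix.

\begin{lemma}[Incoming waves]\label{lem:packet}
There is $h_0\in H^2\cap\Ran P_c$ such that
\begin{gather}
 \|e^{-itH}H^jh_0\|_{W^{2,s}}\lec_s\LR{t}^{-3(1/2-1/s)}
 \qquad(2\le s<6,\ j=0,1),\label{decay}\\
 c_*:=\int_\R e^{ie_0t}\big(\phi_0,g(e^{-itH}h_0)\big)\,dt\ne0 .\label{cstar}
\end{gather}
\end{lemma}

\subsection{Solutions on long time intervals}

We choose three parameters, in this order: a small $\theta$, a small $\mu$, and
a large $T_1$. Implicit constants may depend on $\theta$, except in the one
place where $\theta$ is fixed. They never depend on $\mu$, on $T_1$, or on the
integer $M$ below. For $t\ge T_1$ put
\begin{equation}\label{scales}
 \rho(t)=t^{-1/(2p-2+2\ga)},\qquad\text{so that}\qquad
 \ka=\rho^{p-1},\quad\ka t^{1/2}=\rho^{-\ga},\quad
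 \ka^{1/2}\le\rho,\quad t\ge\rho^{-4}.
\end{equation}
Divide $[T_1,\infty)$ into \emph{blocks} $I_j=[t_j,t_{j+1}]$ with
$t_{j+1}=(1+\theta)t_j$. On a block, $\rho$ and $\ka$ vary by a factor
$1+O(\theta)$. Any positive power of $\rho$ is geometrically summable over the
blocks.

\medskip\noindent{\bf The target amplitude.}
For $z,q\in\C$, let $\Phi(z,q)=(\phi_*,g(z\phi_0+q\phi_*))$. Let $\Phi_0(z,q)$ be
its average over the phase of $z$. By gauge covariance and complex conjugation,
\[
 \Phi_0(z,q)=-q\,W(|z|,|q|)
\]
with $W$ real. Since $g\in C^2$ and $\Phi_0(z,0)=0$, the function $W$ is $C^1$.
It is homogeneous of degree $p-1$, and
$W(1,0)=\frac{p+1}2\int\phi_0^{p-1}\phi_*^2>0$. We have
$\sqrt\mu\,q_\ka\lec\sqrt\mu\,\rho$. So the implicit function theorem and Lemma
\ref{lem:chi} define $m(t)$ such that
\begin{equation}\label{defm}
 W(m,\sqrt\mu\,q_\ka)=a(\ka),\qquad m\sim\rho,\qquad|\dot m|\lec\rho/t .
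\end{equation}

\medskip\noindent{\bf The packets.}
Let $T_{n+1}=T_n(1+\rho(T_n)^{1/10})$ and $L_n=\rho(T_n)^{-3/2}$. We call
$U_n=[T_n-L_n,T_n+L_n]$ a \emph{window} and $J_n=[T_n+L_n,T_{n+1}-L_{n+1}]$ a
\emph{gap}. A block meets $O(\rho^{-1/10})$ windows.

Fix $M$. Let $k_1,\dots,k_M\in\C$ satisfy $|k_n|\le\rho(T_n)$, and let $k_n=0$
for $n>M$. Define $b_n\in\C$ by $ic_*|b_n|^{p-1}b_n=k_n$, and put
\[
 r_n(t)=b_ne^{-ie_0T_n}e^{-i(t-T_n)H}h_0,\qquad r=\sum_nr_n .
\]
Then $i\int_\R e^{ie_0t}(\phi_0,g(r_n))\,dt=k_n$. Since
$|b_n|\lec\rho(T_n)^{1/5}$, we have
$\sum_{T_n\ge t}|b_n|\lec\rho(t)^{1/10}$.

Let $T_n$ be the point of the sequence nearest to $t$. For $18/5\le s\le6$,
\eqref{decay} and the Sobolev embedding give
\begin{equation}\label{r1}
 \|r_n(t)\|_{W^{1,s}}\lec|k_n|^{1/p}\LR{t-T_n}^{-2/3},\qquad
 \|(r-r_n)(t)\|_{W^{1,s}}\lec(t\rho^{1/10})^{-2/3}\le\rho^2 .
\end{equation}
In particular $\|r\|_{W^{1,s}}\lec\rho$ on the gaps. Using \eqref{decay} with the
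exponents $3$ and $5$, we also get
\begin{equation}\label{r2}
 \|r(t)\|_s\lec\rho^{1/10}\ \ (3\le s\le6),\qquad
 \|r\|_{L^2_tL^6}\lec1,\qquad\|Hr\|_{L^1(J_n;L^6)}\lec T_n^{1/10}.
\end{equation}

\medskip\noindent{\bf The solution.}
Let $T^*=T_{M+1}-L_{M+1}$, and let $\psi$ solve \eqref{NLS} with
\[
 \psi(T^*)=m(T^*)\phi_0+\sqrt\mu\,\chi_{\ka(T^*)}+r(T^*).
\]
It is global, and $\sup_t\|\psi\|_{H^1}\lec\sqrt\mu$. In the rest of this section
we use the linear decomposition
\[
 \psi=z\phi_0+r+y,\qquad z=(\phi_0,\psi),\qquad Z=e^{ie_0t}z,\qquad F=g(\psi).
\]
Thus $i\dot Z=e^{ie_0t}(\phi_0,F)$ and $i\pd_ty=Hy+P_cF$.

Choose continuous maps $\Lambda_n:\C\to\{|k|\le\rho(T_n)\}$ such that
\[
 \Lambda_n(Z)=(m(T_n)-|Z|)\frac Z{|Z|}\qquad\text{if }
 \big||Z|-m(T_n)\big|\le\min\big(\rho(T_n),m(T_n)/2\big).
\]
The solution depends continuously on $(k_1,\dots,k_M)$. By Brouwer's theorem, we
can therefore choose these numbers so that
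\begin{equation}\label{feedback}
 k_n=\Lambda_n\big(Z(T_n+L_n)\big),\qquad1\le n\le M .
\end{equation}

Finally, with $\chi=\chi_{\ka(t)}$, write
\[
 y=\zeta\chi+\e,\qquad\beta=(\chi,\e)=(\chi,y)-\zeta,
\]
where $\zeta$ solves the linear equation $i\dot\zeta=-\ka^2\zeta-i\ka^2\beta$
with $\zeta(T^*)=\sqrt\mu$. Then $\e(T^*)=0$, and
\begin{equation}\label{eqe}
 i\pd_t\e=H_\ka\e+\cF+i\ka^2\beta\chi,\qquad
 \cF=P_cF+a(\ka)q[y]w-i\zeta\pd_t\chi .
\end{equation}
The last term of the equation damps $\beta$ backward in time.

\subsection{Uniform estimates}

For $t\in I_j$, the norms $X$, $Y$, $S$ refer to the interval $I_j\cap[t,T^*]$
and the parameter $\ka(t_j)$.

\begin{proposition}\label{prop:boot}
For all $t\in[T_1,T^*]$, with $\rho=\rho(t)$,
\begin{gather}
 \big||z(t)|-m(t)\big|\le\rho^{1+4\ga},\label{B1}\\
 \|Ky(t)\|_2+\|By\|_{L^2((t,T^*);W^{1,6})}\le\rho^{1-2\ga},\label{B2}\\
 \|\e(t)\|_2\le\mu^{1/4}\rho^\ga,\qquad\|\e\|_X\le\mu^{1/8}\rho^\ga .\label{B3}
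\end{gather}
\end{proposition}

\begin{proof}
The inequalities are strict at $T^*$, since $\|K\chi_\ka\|_2\lec\ka^{1/2}$. Their
left sides are continuous in $t$ on each block; for the $X$ norm this is because
$q[\e]\in H^1_{loc}(\R)$. So it suffices to assume them on $[t_*,T^*]$ and to
improve them there. All time intervals below are intersected with $[t_*,T^*]$.

\medskip\noindent{\bf Step 1: Bounds at a fixed time.}
We have $\|y\|_2+|\zeta|\lec1$. By \eqref{logsob} with $\ell=\rho^2$, and by Lemma
\ref{lem:chi},
\begin{equation}\label{pw}
 |q[y]|+|q[\e]|+\|\nabla y\|_2+\|y\|_s+\|\e\|_s\lec\rho^{1-3\ga}
 \qquad(18/5\le s\le6).
\end{equation}
Interpolation with $L^2$ and \eqref{r2} give
$\|\psi\|_{3(p-1)/2}\lec\rho^{1/10}$.

Write $\psi=\psi_1+By$, where $\psi_1=z\phi_0+r+C_0A^{-2}y$. By Young's
inequality,
\[
 |\psi|^{p-1}(|\psi|+|\nabla\psi|)\lec(|\psi_1|+|\nabla\psi_1|)^p
 +|\psi|^{p-1}(|By|+|\nabla By|).
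\]
Hence, by \eqref{r1},
\begin{equation}\label{Fpw}
 \|F\|_{W^{1,6/5}}\lec\rho^p+\|y\|_{6p/5}^p+\rho^{1/5}\|By\|_{W^{1,6}}
 +\sum_n1_{U_n}(t)|k_n|\LR{t-T_n}^{-2}.
\end{equation}
On the gaps we also have $\|\psi\|_s\lec\rho^{1-3\ga}$ for $18/5\le s\le6$.

\medskip\noindent{\bf Step 2: The amplitude of the solitary wave.}
Consider first a window $U_n$ which meets $[t_*,T^*]$, with $n\le M$. On it,
$\|\psi-r_n\|_6\lec\rho^{1-3\ga}$. Therefore
\[
 \int_{U_n}|(\phi_0,F-g(r_n))|\,dt
 \lec\rho^{1-3\ga}\int\|r_n\|_6^{p-1}dt+L_n\rho^{p(1-3\ga)}\lec\rho^{7/5}.
\]
Also $\int\|r_n\|_6^p\,dt\lec|k_n|$, and the part of this integral outside the
window is $O(\rho/L_n)$. It follows that
\begin{equation}\label{window}
 |Z(t)-Z(T_n+L_n)|\lec|k_n|+\rho^{7/5}\qquad(t\in U_n),
\end{equation}
and, if $T_n-L_n\ge t_*$, that $Z(T_n-L_n)=Z(T_n+L_n)+k_n+O(\rho^{7/5})$. By
\eqref{B1}, the explicit formula for $\Lambda_n$ applies in \eqref{feedback}.
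Thus
\begin{equation}\label{reset}
 |k_n|=\big||z(T_n+L_n)|-m(T_n)\big|,\qquad
 |z(T_n-L_n)|=m(T_n)+O(\rho^{7/5}).
\end{equation}

On a gap $J_n$ we use the conservation of energy, in the form
\[
 \frac d{dt}\Big(\frac{e_0}2|z|^2-\frac1{p+1}\|\psi\|_{p+1}^{p+1}\Big)
 =\LR{Hr+Hy,iF}.
\]
Let $\omega_n=\|By\|_{L^2(J_n;W^{1,6})}\lec\rho^{1-2\ga}$. Note that
$|(Hy,F)|=|(ABy,AF)|$. By Step 1 and \eqref{r2}, the oscillation of $|z|^2$ on
$J_n$ is at most a constant times
\[
 \rho^3+\rho^{p(1-3\ga)}t^{1/10}
 +\omega_n\big(\rho^{p(1-3\ga)}(t\rho^{1/10})^{1/2}+\rho^{1/5}\omega_n\big)
 \lec\rho^{5/2}+\rho^{1+34\ga}\omega_n .
\]
Here we used $\rho^{p(1-3\ga)}t^{1/2}\le\rho^{1-16\ga}$ and $1/20=50\ga$.

Now $|z|\sim\rho$, and $m$ varies by $O(\rho^{11/10})$ on $[T_n,T_{n+1}]$. At the
right end of $J_n$ we have \eqref{reset} with index $n+1$, or else the data at
$T^*$. Together with \eqref{window}, this gives
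\[
 |k_n|+\big||z(t)|-m(t)\big|\lec\rho^{11/10}+\rho^{34\ga}\omega_n
 \lec\rho^{1+32\ga}\qquad(t\in U_n\cup J_n),
\]
where the bound on $k_n$ holds whenever $U_n$ meets $[t_*,T^*]$. This improves
\eqref{B1}. Summing over the windows which meet one block and $[t_*,T^*]$, we
also obtain
\begin{equation}\label{ksum}
 \sum|k_n|^2\lec\rho^{21/10}+\rho^{68\ga}\rho^{2-4\ga}\lec\rho^2 .
\end{equation}

\medskip\noindent{\bf Step 3: The size of the nonlinearity.}
By Lemma \ref{lem:chi}, $\|y\|_{6p/5}\lec\rho+\|\e\|_{6p/5}$. Young's inequality
gives $|\e|^p\lec|q[\e]\phi_*|^p+|\e|^{p-1}|\xi[\e]|$. So by \eqref{pw} and
\eqref{B3},
\begin{align*}
 \|\e\|_{6p/5}^p&\lec|q[\e]|^p
 +\|\e\|_2^{(5-p)/2}\|\e\|_6^{(3p-7)/2}\|\xi[\e]\|_6\\
 &\lec\rho^{1-3\ga}|q[\e]|^2+\rho^{1-2\ga}\|\xi[\e]\|_6 .
\end{align*}
By \eqref{XY} and \eqref{B3}, this is $O(\rho^{1-\ga})$ in $L^2_t$ on each block.
We also have $\rho^pt^{1/2}=\rho^{1-\ga}$. Inserting these bounds and
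\eqref{ksum} in \eqref{Fpw}, and summing over the blocks, we get
\begin{equation}\label{FL2}
 \|F\|_{L^2((t,T^*);W^{1,6/5})}\lec\rho(t)^{1-\ga}.
\end{equation}
Now \eqref{KB}, applied backward from $T^*$, improves \eqref{B2}.

The quantities $|z|^2+\|r+y\|_2^2$ and $\|r\|_2$ are conserved, and
$\frac d{dt}\LR{r,y}=\LR{r,-iF}$. By \eqref{r2} and \eqref{FL2}, it follows that
$\|y\|_2^2=\mu+O(\rho^{1-\ga})$. Since
$\|y\|_2^2=|\zeta|^2+2\Re\bar\zeta\beta+\|\e\|_2^2$, the number
$\Delta_\zeta=\big||\zeta|-\sqrt\mu\big|$ satisfies
\begin{equation}\label{zeta}
 \Delta_\zeta\lec\rho^\ga\le\sqrt\mu,\qquad
 \sqrt\mu\,\Delta_\zeta\lec\sqrt\mu\,|\beta|+\|\e\|_2^2+\rho^{1-\ga}.
\end{equation}

\medskip\noindent{\bf Step 4: The source in the equation for $\e$.}
Let $I=I_j\cap[t,T^*]$ and $\cB=\|\ka\beta\|_{L^2(I)}$. We claim that
\begin{equation}\label{claim}
 \|\cF\|_Y\lec\sqrt\mu\,(\rho^\ga+\cB).
\end{equation}
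Terms of size $o(\rho^\ga)$ are admissible, since $T_1$ is large in terms of
$\mu$.

By Lemma \ref{lem:chi}, $|\pd_t\chi|_\ka\lec(\ka t)^{-1}$. So
$\|\zeta\pd_t\chi\|_Y\lec\sqrt\mu\,(\ka t^{1/2})^{-1}=\sqrt\mu\,\rho^\ga$. Put
$q=q[y]$. By \eqref{FL2} and \eqref{pw}, the norm of $P_cF+aqw$ in
$L^2(I;L^{6/5})$ is $O(\rho^{1-4\ga})$. It remains to bound in $S$ the function
\[
 (\phi_*,F)+aq=f_1+f_2+f_3,
\]
where
\[
 f_1=(\phi_*,F)-\Phi(z,q),\qquad f_2=(\Phi-\Phi_0)(z,q),\qquad
 f_3=q\big(a-W(|z|,|q|)\big).
\]

\smallskip\noindent\emph{The term $f_1$.} We have
\[
 |F-g(z\phi_0+q\phi_*)|\lec(|z\phi_0|+|q\phi_*|+|y|)^{p-1}(|\xi[y]|+|r|)+|r|^p .
\]
Since $\phi_*\in L^{6p/5}\cap L^6$, H\"older's inequality and \eqref{pw} give
\[
 |f_1|\lec\ka\rho^{-12\ga}\big(\|\xi[y]\|_6+\|r\|_6\big)+\|r\|_{6p/5}^p .
\]
Now $\|\xi[y]\|_{L^2(I;L^6)}\lec\ka t^{1/2}+\|\e\|_X\lec\rho^{-\ga}$. So the first
term is $O(\ka^{1/2}\rho^{1-13\ga})$ in $L^2(I)$. By \eqref{r1} and
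$|k_n|\le\rho(T_n)$, the second is $O(\rho^{9/10})$ in $L^{4/3}(I)$. Thus
$\|f_1\|_S\lec\rho^{9/10}$.

\smallskip\noindent\emph{The term $f_2$.} This term oscillates with the phase of
$z$. Let
\[
 \Psi(z,q)=\frac1{2\pi}\int_0^{2\pi}\vartheta\,(\Phi-\Phi_0)(e^{i\vartheta}z,q)\,d\vartheta .
\]
Its derivative with respect to the phase of $z$ is $\Phi-\Phi_0$. Moreover
$|D^l\Psi|\lec(|z|+|q|)^{p-l}$ for $l=0,1$. Since $i\dot z=e_0z+(\phi_0,F)$,
\[
 f_2=-\frac1{e_0}\frac d{dt}\Psi(z,q)+f_4,\qquad
 |f_4|\lec\ka\rho^{-12\ga}\big(|(\phi_0,F)|+|\dot q|\big).
\]
We have $i\dot q=(A^2w,By)+(w,F)$. So \eqref{B2} and \eqref{FL2} give
$\|f_4\|_S\lec\rho$. For $|\tau|\le1$, the Fourier transform of
$1_I\frac d{dt}\Psi$ is bounded by $|\tau||\widehat{1_I\Psi}|+2\sup_I|\Psi|$. For
$|\tau|\ge1$ we use the $L^2$ norm of $f_2$ itself. Altogether,
\[
 \|f_2\|_S\lec\rho+\|\Psi\|_{L^2(I)\cap L^\infty(I)}+\|f_2\|_{L^2(I)}
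 \lec\rho^{1-16\ga}.
\]

\smallskip\noindent\emph{The term $f_3$.} Write $q_\e=q[\e]$, so that
$q=\zeta q_\ka+q_\e$. By \eqref{defm}, \eqref{B1} and \eqref{zeta},
\begin{align*}
 |f_3|&\lec(\sqrt{\mu\ka}+|q_\e|)(\rho+|q_\e|)^{p-2}
 \big(\rho^{1+4\ga}+|q_\e|+\ka^{1/2}\Delta_\zeta\big)\\
 &\lec\sqrt\mu\,\ka^{3/2}(\rho^{4\ga}+\Delta_\zeta)+\sqrt\mu\,\ka|q_\e|
 +\rho^{p-2}|q_\e|^2+|q_\e|^3 .
\end{align*}
We estimate the first two terms in $L^2(I)$, and the last two in $L^{4/3}(I)$.
Using \eqref{XY}, \eqref{zeta} and $\rho^{p-2}\le\ka^{1/2}$, we obtain
\[
 \|f_3\|_S\lec\sqrt\mu\,\rho^{3\ga}+\sqrt\mu\,\cB
 +\rho^{-\ga}\big(\sup_I\|\e\|_2^2+\rho^{1-\ga}\big)
 +\sqrt\mu\,\|\e\|_X+\|\e\|_X^2+\|\e\|_X^3 .
\]
With \eqref{B3}, this proves \eqref{claim}.

\medskip\noindent{\bf Step 5: The remainder $\e$.}
We apply Lemma \ref{lem:Hk} to \eqref{eqe} with the fixed parameter
$\ka_j=\ka(t_j)$. By Lemma \ref{lem:chi} and \eqref{XY},
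\[
 \|(H_\ka-H_{\ka_j})\e\|_Y+\ka_j\|(\chi-\chi_{\ka_j},\e)\|_{L^2(I)}
 \le C\theta\|\e\|_X,\qquad\|\ka^2\beta\chi\|_Y\le C\cB,
\]
with $C$ independent of $\theta$. We fix $\theta$ so small that the first bound
can be absorbed. Then
\begin{equation}\label{Xe}
 \|\e\|_X\lec\sup_I\|\e\|_2+\cB+\|\cF\|_Y .
\end{equation}
On the other hand, \eqref{eqe} gives
$\frac d{dt}\|\e\|_2^2=2\ka^2|\beta|^2+2\LR{\e,-i\cF}$. So, if $t'$ is the right
end of $I$,
\begin{equation}\label{L2e}
 \|\e(t)\|_2^2+2\cB^2\le\|\e(t')\|_2^2+C\|\e\|_X\|\cF\|_Y .
\end{equation}
From \eqref{B3}, \eqref{claim} and \eqref{L2e} we get
$\cB\lec\mu^{1/4}\rho^\ga$. Hence $\|\cF\|_Y\lec\sqrt\mu\,\rho^\ga$, and
\eqref{Xe} gives $\|\e\|_X\lec\mu^{1/4}\rho^\ga$. We now sum \eqref{L2e} over the
blocks between $t$ and $T^*$, using $\e(T^*)=0$. This yields
$\|\e(t)\|_2^2\lec\mu^{3/4}\rho^{2\ga}$. For small $\mu$, both bounds in
\eqref{B3} are improved.
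\end{proof}

\subsection{Passage to the limit}

Let $M\to\infty$. Along a subsequence, each $k_n$ converges. Since the tails of
$\sum|b_n|$ are uniformly small, $r(t)$ converges in $H^1$ to $e^{-itH}\eta_+$
for some $\eta_+\in H^1\cap\Ran P_c$.

The solutions are bounded in $L^\infty_tH^1$, and in $L^2_tW^{1,6}$ on bounded
intervals. They are equicontinuous in $H^{-1}$. So a further subsequence
converges weakly in $H^1$, locally uniformly in $t$. By local compactness in
$L^p$, the limit $\psi$ solves \eqref{NLS}, and
$\|\psi(0)\|_{H^1}\lec\sqrt\mu$.

The bounds \eqref{B1}, \eqref{B3}, \eqref{pw} and \eqref{zeta} pass to the weak
limit. Thus $v=\psi-e^{-itH}\eta_+$ satisfies, for $t\ge T_1$,
\[
 \|\nabla v(t)\|_2\lec\rho^{1-3\ga},\qquad
 \inf_\vartheta\|v(t)-e^{i\vartheta}\sqrt\mu\,\chi_{\ka(t)}\|_2\lec\rho^\ga .
\]
By Lemma \ref{lem:chi}, this is the asserted asymptotic behavior.

Suppose that \eqref{AC} held, with some final state $\eta_+'$. Since
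$\psi(t)\to0$ weakly, we would have $m_\infty=0$. So $e^{itH}v(t)$ would converge
in $H^1$ to $\eta_+'-\eta_+\in\Ran P_c$, a function of mass $\mu$. But
$\LR{Hv,v}\to0$, so this function would lie in the kernel of $H$. This
contradicts Assumption 1. Theorem \ref{thm3} is proved, and with it Theorem
\ref{thm0}.\qed

\section{Appendix: incoming waves}

Here we prove Lemma \ref{lem:packet}. We use the following fact \cite{JN}: for
$\varphi\in C_c^\infty(\R)$, the operator $\varphi(H)$ is bounded from $L^{s_1}$
to $L^{s_2}$ whenever $1\le s_1\le s_2\le\infty$.

\medskip\noindent{\bf Decay.}
We show that \eqref{decay} holds for every $h_0=\varphi(H)h_1$ with
$\varphi\in C_c^\infty((0,\infty))$ and $h_1$ a Schwartz function. This class is
invariant under $H$, so it suffices to bound $u=e^{-itH}h_0$ in $L^s$.

Since $\si>3/2$, the operator $R_0(\tau):L^{2,\si}\to L^{2,-\si}$ is $C^1$ in
$\tau>0$. Hence so is $R(\tau)=(1+R_0(\tau)V)^{-1}R_0(\tau)$. By Stone's formula,
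$u$ is therefore the Fourier transform in time of a $C^1_c$ function with values
in $L^{2,-\si}$. So $b(t)=\|Vu(t)\|_{L^1\cap L^2}$ satisfies
$\LR{t}b\in L^2\cap L^\infty$, and in particular $b\in L^1$. Also
$h_0\in L^1\cap L^2$. Let $\alpha=3(1/2-1/s)<1$. For $t\ge1$, Duhamel's formula
and the free dispersive estimate give
\[
 \|u(t)\|_s\lec t^{-\alpha}+\int_0^t(t-t')^{-\alpha}b(t')\,dt'\lec t^{-\alpha}.
\]
Negative times are symmetric, and for $|t|\le1$ we use the $H^1$ bound.

\medskip\noindent{\bf Nonvanishing.}
Write $c_*(h_0)$ for the integral in \eqref{cstar}. Let $\Xi$ be smooth, with
$\Xi=0$ on $(-\infty,1]$ and $\Xi=1$ on $[2,\infty)$. By \eqref{homK}, if $h$ has
spectral support in $[1,\infty)$, then
\begin{equation}\label{high}
 \|e^{-itH}h\|_{L^\infty_tH^j\cap L^2_tW^{j,6}}\lec\|h\|_{H^j},\qquad j=0,1 .
\end{equation}
So $c_*$ is continuous in the $H^1$ norm on such functions. It therefore suffices
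to find a Schwartz function $h_1$ with $c_*(\Xi(H)h_1)\ne0$. We can then take
$h_0=\Xi(H)(1-\Xi(H/R))h_1$ with $R$ large.

Let $h_1=\nu^{-3/2}e^{-|x|^2/\nu^2}$ with $\nu$ small, and put
\[
 u=e^{-itH}\Xi(H)h_1,\qquad u_0=e^{it\Delta}h_1=\nu^{-3/2}U(t/\nu^2,x/\nu),
\]
where $U=(1+4it)^{-3/2}e^{-|x|^2/(1+4it)}$. We have
$\|Vu_0(t)\|_2\lec\min(1,|\nu/t|^{3/2})$. So Duhamel's formula and \eqref{high}
give
\[
 \|u-\Xi(H)u_0\|_{L^3_tL^{18/5}}\lec\|Vu_0\|_{L^1_tL^2}\lec\nu .
\]
On the spectrum of $H$, $1-\Xi$ agrees with a function in $C_c^\infty$. Hence
\[
 \|(1-\Xi(H))u_0\|_{L^3_tL^{18/5}}\lec\|u_0\|_{L^3_tL^{8/3}}\lec\nu^{7/24}.
\]
Thus $u-u_0=o(\nu^{1/6})$ in $L^3(\phi_0\,dx\,dt)$. By \eqref{high} and the
Sobolev embedding, $u-u_0=O(\nu^{-1})$ in $L^{10}_{t,x}$. Interpolating,
\[
 \|u-u_0\|_{L^p(\phi_0dxdt)}=o(\nu^{5/p-3/2}),\qquad\text{while}\qquad
 \|u_0\|_{L^p_{t,x}}=C\nu^{5/p-3/2}.
\]
By scaling and dominated convergence, it follows that
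\[
 c_*(\Xi(H)h_1)=-\nu^{5-3p/2}\Big(\phi_0(0)\iint|U|^{p-1}U\,dx\,dt+o(1)\Big).
\]
Finally, a Gaussian integration gives
\[
 \int|U|^{p-1}U\,dx=\pi^{3/2}|1+4it|^{(9-3p)/2}\big((1+4it)(p-4it)\big)^{-3/2}.
\]
The argument of $(1+4it)(p-4it)$ is at most
$\arctan\frac{p-1}{2\sqrt p}<\pi/4$ in absolute value. So the right side has
positive real part for every $t$, and the double integral is not zero.\qed

\end{document}
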